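\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lcm}{\operatorname{lcm}}

\title[Quantum unique ergodicity for cat maps]
{On the rate of quantum unique ergodicity for cat maps in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A matrix $A\in\Sp(2d,\Z)$ defines an automorphism of the torus
$\T^{2d}=\R^{2d}/\Z^{2d}$.  For each positive integer $N$ this automorphism
has a quantum counterpart, the cat map of Hannay and Berry \cite{HB}, which is
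a unitary operator on the space $\HH_N$ of complex functions on $(\Z/N\Z)^d$.
We ask how evenly its eigenfunctions are spread over the torus when $N$ is a
typical large integer.

Write $e(z)=e^{2\pi iz}$.  Points of the torus are column vectors.  Frequencies
are row vectors $n=(n_1,n_2)\in\Z^d\times\Z^d$, on which $A$ acts from the
right, preserving the form $\omega(n,n')=n_1\cdot n_2'-n_2\cdot n_1'$.  To a
frequency $n$ and to a smooth function $f$ on the torus one attaches the
operators
\begin{gather*}
(T_N(n)\psi)(y)=e\Big(\frac{n_1\cdot n_2}{2N}\Big)
e\Big(\frac{n_2\cdot y}{N}\Big)\psi(y+n_1),\\
\Op_N(f)=\sum_n\hat f(n)T_N(n).
\end{gather*}
We make the usual assumption that $A\equiv I\pmod 2$; every matrix in
$\Sp(2d,\Z)$ has a power with this property.  There is then a unitary operator
$U=U_N(A)$, unique up to a scalar, with
\begin{equation}
\label{egorov}
U^*T_N(n)U=T_N(nA)\qquad(n\in\Z^{2d}),
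\end{equation}
see \cite{kelmer,KORS}.  The deviation of its eigenfunctions from uniform
distribution is measured by
\[
\Delta(f,N)=\max_{\psi,\psi'}
\Big|\langle\Op_N(f)\psi,\psi'\rangle-\langle\psi,\psi'\rangle\int f\Big|,
\]
where $\psi,\psi'$ run over all eigenfunctions of $U$ of norm $1$.  Quantum
unique ergodicity is the assertion that $\Delta(f,N)\to0$ for each $f$.

Here is what has been known.  Suppose that $A$ is ergodic, that is, none of its
eigenvalues is a root of unity.  Then most members of any basis of
eigenfunctions are uniformly distributed \cite{BdB}.  However, Faure,
Nonnenmacher and De Bi\`evre \cite{FND} showed that already for $d=1$ quantum
unique ergodicity fails along a thin sequence of $N$, so some $N$ must be
excluded.  For $d=1$, Kurlberg and Rudnick \cite{KR} proved that
$\Delta(f,N)\to0$ along a set of asymptotic density~$1$.  Bourgain
\cite{bourgain-cat} strengthened this to $\Delta(f,N)\ll_f N^{-\delta}$ for
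some $\delta>0$, and Ostafe, Shparlinski and Voloch \cite{OSV} showed that any
$\delta<1/60$ is admissible.

For $d\ge2$ there is a further obstruction.  Kelmer \cite{kelmer} found that a
nonzero $A$-invariant rational subspace which is isotropic, meaning that
$\omega$ vanishes on it, gives rise to eigenfunctions concentrated on a
subtorus.  These are known as scars.  Kurlberg, Ostafe, Rudnick and Shparlinski
\cite{KORS} proved that $\Delta(f,N)\to0$ along a set of density~$1$, provided
that there is no such subspace, the eigenvalues of $A$ are distinct, and no
ratio of two of them is a root of unity.  Their argument gains only from the
prime factors of $N$ modulo which the characteristic polynomial splits
completely.  For each $\epsilon>0$ these primes have a product less than
$N^\epsilon$ for a positive proportion of $N$, so the analog of Bourgain's
theorem was left open for $d\ge2$.  Bhakta and Shparlinski \cite{BS} have
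obtained a power saving when $N$ runs through powers of a suitable prime.  For
unrestricted $N$ there are results on the entropy \cite{riviere} and the
support \cite{DJ,kim} of the limiting measures.

We prove the power saving in every dimension, for every matrix for which it can
hold.  Call $A$ \emph{anisotropic} if no power $A^k$, $k\ge1$, preserves a
nonzero isotropic subspace of $\Q^{2d}$.  Such a matrix is ergodic, since a
line is isotropic.  Put $\|f\|=\sum_n|n||\hat f(n)|$.  Implied constants may
depend on $A$, but not on $f$.

\begin{thm}
\label{thm:main}
Results on $\Delta(f,N)$:
\begin{enumerate}
\item
Suppose $A$ is anisotropic.  There are a number $\delta>0$, depending only on
$d$, and a set of integers $\NN$ such that
\[
\Delta(f,N)\ll\|f\|N^{-\delta}
\]
for all $N\in\NN$ and all smooth $f$.  The set $\NN$ contains all but
$O(x\log\log x/\sqrt{\log x})$ of the integers up to $x$, and all but
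$O(x^{2/3})$ of the primes up to $x$.
\item
Suppose $A$ is not anisotropic.  There are a trigonometric polynomial $f$ and a
number $c>0$ such that $\Delta(f,N)\ge c$ for every $N$.
\end{enumerate}
\end{thm}

Part 2 is a small extension of Kelmer's construction.  Part 1 covers all the
matrices of \cite{KORS}, since each of them has the same invariant subspaces as
its powers.  It also allows repeated eigenvalues.  For example, let
$A=A_0\oplus A_0$ consist of two uncoupled copies of one map of $\T^2$.  If
$A_0=\left(\begin{smallmatrix}7&12\\4&7\end{smallmatrix}\right)$, then
$\omega(v,vA^k)$ is a nonzero multiple of the form
$3(x_1^2+x_2^2)-(y_1^2+y_2^2)$, which has no nontrivial rational zero, and
part 1 applies.  If
$A_0=\left(\begin{smallmatrix}1&2\\2&5\end{smallmatrix}\right)$, then part 2
applies.  Our $\delta$ is effective but very small, and for $d=1$ it does not
compete with \cite{OSV}.

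We deduce part 1 from a stronger statement, in which the state need not be an
eigenfunction.  Let $\E_j$ denote the mean value of a sequence that is periodic
in $j$.

\begin{thm}
\label{thm:states}
Suppose $A$ is anisotropic.  With $\delta$ and $\NN$ as in
Theorem~\ref{thm:main}, we have
\[
\E_j\Big|\langle\Op_N(f)U^j\psi,U^j\psi\rangle-\int f\Big|^2
\ll\|f\|^2N^{-2\delta}
\]
for all $N\in\NN$, all smooth $f$, and all unit vectors $\psi\in\HH_N$.
\end{thm}

When $A$ is not anisotropic, one would like to know all the ways in which
uniform distribution can fail.  A probability measure $\mu$ on $\T^{2d}$ is a
\emph{semiclassical measure} along a set $\mathcal S$ if there are
$N_i\to\infty$ in $\mathcal S$ and eigenfunctions $\psi_i\in\HH_{N_i}$ of norm
$1$ with $\langle\Op_{N_i}(f)\psi_i,\psi_i\rangle\to\int f\,d\mu$ for all
smooth $f$.  For a subspace $W$ of $\Q^{2d}$, let $\T_W$ be the subtorus on
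which $e(n\cdot x)=1$ for all $n\in W\cap\Z^{2d}$.  By a \emph{linear scar} we
mean the Haar probability measure on a coset $z+\T_W$, where $z$ is a rational
point and $W$ is isotropic and invariant under a power of $A$.  The choice
$W=0$ gives Lebesgue measure.  Our third theorem shows that for most $N$ nothing
else occurs.

\begin{thm}
\label{thm:scars}
Results on semiclassical measures:
\begin{enumerate}
\item
Suppose $A$ is ergodic and $\epsilon>0$.  There is a set of integers of lower
density at least $1-\epsilon$, containing all but $O(x^{2/3})$ of the primes up
to $x$, along which every semiclassical measure is a countable convex
combination of linear scars.
\item
There is an ergodic $A\in\Sp(4,\Z)$ for which this conclusion fails along every
set of density $1$.
\end{enumerate}
\end{thm}

The earlier work on almost all $N$ bounds matrix elements by counting solutions
of congruences in powers of $A$.  We use instead the fact that the squared
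moduli of the numbers $\langle T_N(n)\psi,\psi\rangle$ are their own Fourier
transform.  This identity is well known in quantum information theory, see for
instance \cite{GNW}.  It turns the quantum problem into an average of classical
exponential sums.  An uncertainty principle shows that the sums without
cancellation carry little weight, and the other sums are estimated at primes of
every splitting type.

\section{Preliminary ideas}
\label{sec:prelim}

We write $T$ for $T_N$.  Directly from the definition,
\begin{equation}
\label{heis}
T(n)T(n')=e\Big(\frac{\omega(n,n')}{2N}\Big)T(n+n'),\qquad
T(Nn)=(-1)^{Nn_1\cdot n_2}I,
\end{equation}
and $\tr T(n)=0$ unless $n\equiv0\pmod N$.  In particular,
\[
T(n)T(n')=e(\omega(n,n')/N)\,T(n')T(n),
\]
and $T$ is a homomorphism on any lattice on which $\omega$ vanishes.  Given a
unit vector $\psi\in\HH_N$, put
\[
c(n)=\langle T(n)\psi,\psi\rangle,\qquad\lambda(n)=N^{-d}|c(n)|^2.
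\]
By \eqref{heis}, $\lambda(n)$ depends only on $n$ modulo $N$.  The first lemma
is the identity mentioned above.

\begin{lem}
\label{lem:selfdual}
The function $\lambda$ is a probability measure on $(\Z/N\Z)^{2d}$, and for
each $v\in\Z^{2d}$,
\[
|c(v)|^2=\sum_{w\bmod N}\lambda(w)\,e(\omega(v,w)/N).
\]
\end{lem}

\begin{proof}
As $w$ runs over a set of representatives modulo $N$, the operators
$N^{-d/2}T(w)$ form an orthonormal basis for the inner product $\tr(XY^*)$.  So
the orthogonal projection onto $\psi$ is
$\Pi=N^{-d}\sum_w\overline{c(w)}T(w)$, and
\[
T(v)\Pi T(v)^*=N^{-d}\sum_w\overline{c(w)}\,e(\omega(v,w)/N)T(w).
\]
Take the inner product of both sides with $\Pi$.  On the left we get
$|c(v)|^2$, which proves the formula.  The case $v=0$ shows that $\lambda$ has
total mass $1$.
\end{proof}

The next lemma says that $\lambda$ cannot concentrate on the vectors orthogonal
to a symplectic plane.

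\begin{lem}
\label{lem:uncertainty}
Suppose that $r\mid N$, $(r,N/r)=1$, and $(\omega(v,v'),r)=1$.  Then the set of
$w$ with $\omega(v,w)\equiv\omega(v',w)\equiv0\pmod r$ has $\lambda$-measure at
most $1/r$.
\end{lem}

\begin{proof}
Put $X=T(Nv/r)$ and $Y=T(Nv'/r)$.  Apply Lemma~\ref{lem:selfdual} to the
vectors $(N/r)(av+bv')$ and average over $a,b$ modulo $r$.  This shows that the
measure in question is
\[
r^{-2}\sum_{a,b\bmod r}|\langle X^aY^b\psi,\psi\rangle|^2.
\]
Now $XY=\zeta YX$, where $\zeta=e(\omega(v,v')(N/r)/r)$ is a primitive $r$-th
root of unity, and $X^r=\pm I$.  So the eigenvalues of $X$ have the form
$\theta\zeta^y$ with $\theta$ fixed and $y\in\Z/r\Z$, and the corresponding
spectral projections satisfy $E_yY=YE_{y-1}$.  By Parseval's identity and
Cauchy's inequality,
\begin{align*}
\sum_a|\langle X^aY^b\psi,\psi\rangle|^2
&=r\sum_y|\langle E_yY^b\psi,E_y\psi\rangle|^2\\
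&\le r\sum_y\|E_{y-b}\psi\|^2\|E_y\psi\|^2.
\end{align*}
The sum of the last expression over $b$ is $r$.
\end{proof}

Whenever $A$ is ergodic we use the following notation.  Fix a power $B=A^k$
such that no ratio of distinct eigenvalues of $B$ is a root of unity.  (Take for
$k$ a common multiple of the orders of those ratios of eigenvalues of $A$ which
are roots of unity.)  Let $P$ be the characteristic polynomial of $B$.  It has
degree $D=2d$, and $P(0)=1$.  A \emph{recurrence modulo $n$} is a sequence
$(u_j)_{j\in\Z}$ in $\Z/n\Z$ that satisfies the linear recurrence relation with
characteristic polynomial $P$.  By Lemma~\ref{lem:selfdual},
\begin{equation}
\label{basic}
\E_j|c(vB^j)|^2=\sum_{w\bmod N}\lambda(w)\,\E_j\,e(\omega(vB^j,w)/N),
\end{equation}
and each of the sequences $\omega(vB^j,w)$ is a recurrence modulo $N$.  The next
two sections are devoted to exponential sums with recurrences.

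\section{The prime modulus results}
\label{sec:prime}

A recurrence modulo a prime $\ell$ comes from a linear form on the ring
$\F_\ell[X]/(P)$.  Thus we need a bound for character sums over a cyclic group
of units in such a ring.

\begin{thm}
\label{thm:ring}
For each $D$ there are numbers $\delta_0\in(0,1)$ and $\ell_0$ with the
following property.  Let $\ell>\ell_0$ be prime, let $R$ be a nonzero
commutative $\F_\ell$-algebra of dimension at most $D$, and let $h$ be a unit of
$R$.  Suppose that for each integer $t$ with $1\le t\le\ell^{1/6}$,
\begin{equation}
\label{hyp}
h^t-1\ \text{ is a unit}\qquad\text{and}\qquad\F_\ell[h^t]=R.
\end{equation}
Then $|\E_j\chi(h^j)|\le\ell^{-\delta_0}$ for every nontrivial additive
character $\chi$ of $R$.
\end{thm}

Estimates of this kind are due to Bourgain, who treated products of prime fields
in \cite{bourgain-mordell} and finite commutative rings in
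\cite{bourgain-rings}; see also Peluse \cite{peluse}.  We claim no novelty for
Theorem~\ref{thm:ring}, but we give a direct proof in the form that we need.  It
follows the method of Bourgain, Glibichuk and Konyagin \cite{BGK}, with a
covering argument of Katz and Tao (see \cite{tao}) and the ratio set argument of
\cite{GK}.

We use three standard facts about finite subsets of an abelian group, all of
which are in \cite{TV}.  The Balog--Szemer\'edi--Gowers theorem says that if
$x_1+x_2=x_3+x_4$ has at least $|E|^3/K$ solutions in $E$, then some
$S\subset E$ has $|S|\gg K^{-O(1)}|E|$ and $|S-S|\ll K^{O(1)}|S|$.  The
Pl\"unnecke--Ruzsa inequality says that if $|S-S|\le K|S|$, then a sum of $i$
sets, each equal to $S$ or $-S$, has at most $K^i|S|$ elements.  Ruzsa's
covering lemma says that $X$ is covered by at most $|X+Y|/|Y|$ translates of
$Y-Y$.

Call a subset of $R$ \emph{separated} if the difference of any two distinct
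elements is a unit.  With $J=\lfloor\ell^{1/6}\rfloor$, the set
$\{1,h,\dots,h^J\}$ is separated by \eqref{hyp}.  Note also that $R$ has at most
$D$ maximal ideals.  For a function $\nu$ on $R$ put
$\|\nu\|_2^2=\sum_x|\nu(x)|^2$.

\begin{lem}
\label{lem:flat}
There is a constant $C=C(D)$ for which the following holds when $\epsilon>0$ is
small in terms of $D$, and $\ell$ is large in terms of $D$ and $\epsilon$.  Let
$R,h$ be as in Theorem~\ref{thm:ring}.  Let $\nu$ be a probability measure on
$R$ which is invariant under multiplication by $h$, and which gives mass at most
$\ell^{-1/6}$ to each coset of each maximal ideal.  If
$\|\nu*\nu\|_2^2\ge\ell^{-\epsilon}\|\nu\|_2^2$, then
$\|\nu\|_2^2\le\ell^{C\epsilon}/|R|$.
\end{lem}

\begin{proof}
Write $X\lesssim Y$ if $X\le\ell^{O_D(\epsilon)}Y$, and put
$M=\|\nu\|_2^{-2}$.  We must show that $|R|\lesssim M$.

{\em First step:} We find a set with small doubling.  The quantity
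$\|\phi*\phi\|_2^{1/2}$ is a norm on functions $\phi$, since it is a multiple of
the $L^4$ norm of $\hat\phi$.  If $\phi$ is the part of $\nu$ where
$\nu\le|R|^{-2}$, then
$\|\phi*\phi\|_2\le\|\phi\|_1\|\phi\|_2\le\|\nu\|_2/\ell$, which is negligible.
The rest of $\nu$ is supported on $O_D(\log\ell)$ sets of the form
$E=\{x:a<\nu(x)\le2a\}$.  So one of these sets satisfies
\[
a^4\|1_E*1_E\|_2^2\gtrsim1/M.
\]
We also have $a|E|\le1$, $a^2|E|\le1/M$ and $\|1_E*1_E\|_2^2\le|E|^3$.  It
follows that $a|E|\gtrsim1$ and $a^2|E|\gtrsim1/M$, so that $|E|\lesssim M$.  It
also follows that $\|1_E*1_E\|_2^2\gtrsim|E|/a^2\ge|E|^3$.  By the
Balog--Szemer\'edi--Gowers theorem there is a set $S\subset E$ with
\[
|S|\gtrsim|E|,\qquad|S-S|\lesssim|S|,\qquad\nu(S)\ge a|S|\gtrsim1.
\]

{\em Second step:} We find many units that nearly preserve $S$.  The sets $h^tS$
all lie in $E$, so by Cauchy's inequality
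\[
\sum_{0\le t,t'\le J}|h^tS\cap h^{t'}S|\ge(J+1)^2|S|^2/|E|.
\]
Hence for some $t'$ there are $\gtrsim J$ values of $t\in[0,J]$ with
$|h^{t-t'}S\cap S|\gtrsim|S|$.  Let $G$ be the set of these elements $h^{t-t'}$.
It is separated, and $|G|\ge\ell^{1/12}$ as $\epsilon$ is small.  Further, $G$
contains some $h^u$ with $0<|u|\le J$, so by \eqref{hyp} it lies in no proper
subring of $R$.

Put $V=S-S$.  For $\xi\in R$, let $K(\xi)$ be the least number of translates of
$V$ that cover $\xi V$.  By the Pl\"unnecke--Ruzsa inequality and the covering
lemma, $V+V$ is covered by $\lesssim1$ translates of $V$.  Therefore
\begin{equation}
\label{Krules}
K(\xi\pm\xi')\lesssim K(\xi)K(\xi'),\qquad K(\xi\xi')\le K(\xi)K(\xi').
\end{equation}
If $\xi$ is a unit, then
$|S+\xi^{-1}V|=|\xi S+V|\le|\xi V+V|\lesssim K(\xi)|S|$, and the covering lemma
gives
\begin{equation}
\label{Kinverse}
K(\xi^{-1})\lesssim K(\xi).
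\end{equation}
For $g\in G$, the set $S'=S\cap gS$ satisfies
$|S'+gV|\le|S+V|\lesssim|S'|$ and $S'-S'\subset V$.  So $K(g)\lesssim1$, again
by the covering lemma.

{\em Third step:} We show that $K(\xi)\lesssim1$ for every $\xi\in R$.  Start
with $Z_0=\{0\}$.  Given $Z_i$, let
\[
Q_i=\Big\{\frac{z-z'}{g-g'}:\ z,z'\in Z_i,\ \ g,g'\in G,\ \ g\ne g'\Big\}.
\]
Suppose that $Q_i\ne R$.  Then $Q_i$ is not a subring containing $G$.  So there
is some $\xi\notin Q_i$ which either lies in $G$, or is the difference or the
product of two elements of $Q_i$.  Put $Z_{i+1}=Z_i+\xi G$.  Since
$\xi\notin Q_i$, the sums $z+\xi g$ are distinct, and
$|Z_{i+1}|\ge\ell^{1/12}|Z_i|$.  As $|R|\le\ell^D$, we must have $Q_i=R$ for
some $i\le12D$.  Thus each element of $R$ is obtained from elements of $G$ by
$O_D(1)$ ring operations and inversions of units.  The claim now follows from
\eqref{Krules} and \eqref{Kinverse}.

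{\em Fourth step:} We have $|S+\xi S|\le K(\xi)|V+V|$, so there is an integer
$K_0\lesssim1$ with $|S+\xi S|<K_0|S|$ for all $\xi\in R$.  For any $y$, the set
of $x$ for which $x-y$ is not a unit has $\nu$-measure at most $D\ell^{-1/6}$.
Since $\nu(S)\gtrsim1$ and $\epsilon$ is small, we may choose, one element at a
time, a separated set $Y\subset S$ with $|Y|=K_0$.  For each $\xi\in R$, two of
the sums $s+\xi y$ with $s\in S$, $y\in Y$ coincide, and so
$\xi=(s-s')/(y'-y)$ with $y\ne y'$.  We conclude that
\[
|R|\le|S-S|\,K_0^2\lesssim|E|\lesssim M.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
Fix an $\epsilon$ that is admissible in Lemma~\ref{lem:flat} and has
$C\epsilon\le1/12$.  Let $\mu_h$ be the uniform measure on the group generated by
$h$, so that $\hat\mu_h(\chi)=\E_j\chi(h^j)$.  Let $\nu_0$ be the convolution of
$\mu_h$ with its reflection, and let $\nu_{i+1}=\nu_i*\nu_i$.  The order of $h$
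modulo each maximal ideal exceeds $\ell^{1/6}$.  So $\mu_h$, and hence each
$\nu_i$, gives mass at most $\ell^{-1/6}$ to each coset of a maximal ideal.  Each
$\nu_i$ is also invariant under multiplication by $h$.

Since $\ell^{-D}\le\|\nu_i\|_2^2\le1$, there is some $i\le D/\epsilon$ with
$\|\nu_{i+1}\|_2^2\ge\ell^{-\epsilon}\|\nu_i\|_2^2$.  By Lemma~\ref{lem:flat},
\[
\sum_\chi|\hat\mu_h(\chi)|^{2^{i+2}}=|R|\,\|\nu_i\|_2^2\le\ell^{1/12}.
\]
If $\chi$ is nontrivial, the $J+1$ characters $x\mapsto\chi(h^tx)$ with
$0\le t\le J$ are distinct, because $\{1,h,\dots,h^J\}$ is separated.  They all
give the same value of $\hat\mu_h$.  Thus
$|\hat\mu_h(\chi)|^{2^{i+2}}\le\ell^{-1/12}$, and we may take
$\delta_0=2^{-D/\epsilon-2}/12$.
\end{proof}

\section{The composite modulus results}
\label{sec:composite}

In this section $A$ is ergodic.  To multiply together the savings from the prime
factors of a modulus, we discard the primes at which an order is small, and we
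show that the periods at the remaining primes are usually almost coprime.  This
way of passing from primes to almost all integers is that of Kurlberg and Rudnick
\cite{KR} and Kurlberg and Pomerance \cite[Section 2]{KP}.  In \cite{KP} the
common factors of the numbers $\ell-1$ are controlled by Carmichael's function.
Here the numbers $\ell^m-1$ appear, and we estimate their common factors directly.

Let $\alpha_1,\dots,\alpha_s$ be the distinct complex roots of $P$.  For
$t\ge1$ the number
\[
I_t=\prod_i(\alpha_i^t-1)\prod_{i\ne j}(\alpha_i^t-\alpha_j^t)
\]
is a nonzero integer with $\log|I_t|\ll t$.  Say that a prime $\ell$ is
\emph{low} if $\ell\le\ell_0$, or if $\ell\mid I_t$ for some $t\le\ell^{1/3}$.
Counting the prime factors of the integers $I_t$ with $t\le x^{1/3}$, we get
\begin{equation}
\label{low}
\#\{\ell\le x:\ \ell\text{ is low}\}\ll x^{2/3}.
\end{equation}
If $\ell$ is not low, then the roots of $P$ in $\overline\F_\ell$, and the ratios
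of distinct roots, all have multiplicative order greater than $\ell^{1/3}$.

Put $m=(D+1)!$ and
\[
\rho(M)=\lcm\{p^{b+D}(p^m-1):\ p^b\,\|\,M,\ p\text{ prime}\}.
\]
The roots of $P$ modulo $p$ lie in $\F_{p^m}^\times$, so in $\F_p[X]/(P)$ we have
$(X^{p^m-1}-1)^D=0$, and hence $X^{p^D(p^m-1)}=1$.  Raising this to the power
$p^{b-1}$ gives the same identity modulo $p^b$.  Thus $\rho(M)$ is a period of
every recurrence modulo $M$.  Say that a prime $\ell$ is \emph{independent} of
$M$ if $\ell$ is not low and
\[
\big(\rho(M),\,\ell(\ell^m-1)\big)\le\ell^{1/6}.
\]
In this case $\ell\nmid\rho(M)$, so $\ell\nmid M$, and $\ell$ is independent of
every divisor of $M$.

\begin{lem}
\label{lem:product}
Let $q$ be a squarefree divisor of $n$ such that each prime $\ell\mid q$ is
independent of $n/\ell$.  Let $(u_j)$ be a recurrence modulo $n$ that does not
vanish identically modulo any prime factor of $q$.  Then
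\[
|\E_j\,e(u_j/n)|\le q^{-\delta_0}.
\]
\end{lem}

\begin{proof}
Since $(q,n/q)=1$, we may write
$1/n\equiv a/(n/q)+\sum_{\ell\mid q}a_\ell/\ell\pmod1$ with $\ell\nmid a_\ell$.
Put $L_\ell=\rho(n/\ell)$.  A shift of $j$ by $L_\ell$ does not change $u_j$
modulo $n/\ell$.  So if we replace $j$ by $j+\sum_\ell L_\ell i_\ell$ and average
over each $i_\ell$, we get
\begin{equation}
\label{factor}
|\E_j\,e(u_j/n)|\le\max_j\prod_{\ell\mid q}
|\E_i\,e(a_\ell u_{j+L_\ell i}/\ell)|.
\end{equation}

Fix $\ell$ and $j$, and put $R=\F_\ell[X]/(P)$ and $h=X^{L_\ell}$.  There is a
nonzero linear form $\phi$ on $R$ with $\phi(X^i)\equiv u_i\pmod\ell$ for all
$i$.  The factor at $\ell$ in \eqref{factor} is $|\E_i\chi(h^i)|$, for the
nontrivial character $\chi(x)=e(a_\ell\phi(X^jx)/\ell)$.  By
Theorem~\ref{thm:ring}, it remains to check \eqref{hyp}.

Let $1\le t\le\ell^{1/6}$ and $L=L_\ell t$.  Then $\ell\nmid L$ and
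$(L,\ell^m-1)\le\ell^{1/3}$.  Write $P=\prod_i(X-\beta_i)^{e_i}$ over
$\overline\F_\ell$, with the $\beta_i$ distinct.  The orders of the $\beta_i$ and
of their ratios divide $\ell^m-1$ and exceed $\ell^{1/3}$.  So the $\beta_i^L$
are distinct and different from $1$.  In particular $X^L-1$ is a unit in $R$.  As
$\ell\nmid L$, the polynomial $X^L-\beta_i^L$ has a simple zero at $\beta_i$.
Hence the minimal polynomial of $X^L\in R$ is $\prod_i(Y-\beta_i^L)^{e_i}$.  It
has degree $D$, so $X^L$ generates $R$.
\end{proof}

Let $[M]_\ell$ denote the largest divisor of $M$ with no prime factor exceeding
$\exp(\log^2\ell)$.  Let $\NN_y$ be the set of those $N$ for which every prime
power greater than $y$ that divides $N$ is a prime $\ell$, and this $\ell$ is
independent of $[2N/\ell]_\ell$.  (The factor $2$ is needed only in
Section~\ref{sec:scars}.)  The sets $\NN_y$ increase with $y$, and each of them
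contains all large primes that are not low.

\begin{lem}
\label{lem:density}
For large $y$, and uniformly for $x\ge1$, the number of $N\le x$ outside $\NN_y$
is $O(x\log\log y/\log y)$.
\end{lem}

\begin{proof}
By \eqref{low}, there are $O(xy^{-1/3})$ integers $N\le x$ divisible by a low
prime greater than $y$, or by a proper prime power greater than $y$.  It remains
to count the $N=\ell M$ with $\ell>y$ prime for which
\[
g_\ell(M):=\big(\rho([2M]_\ell),\,\ell(\ell^m-1)\big)>\ell^{1/6}.
\]

We claim that for a prime power $t=p^a$, the number of $M\le z$ with
$t\mid\rho([2M]_\ell)$ is
\begin{equation}
\label{tcount}
\ll z\,t^{-1/m}\log^2\ell.
\end{equation}
Indeed, $t$ divides $p_1^{b+D}(p_1^m-1)$ for some $p_1^b\,\|\,[2M]_\ell$.  If
$p_1=p$, then $2M$ is divisible by $p^{\max(1,a-D)}\ge t^{1/m}$, and this happens
for at most $2zt^{-1/m}$ values of $M$.  Otherwise $p_1^m\equiv1\pmod t$.  Then
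$p_1>t^{1/m}$, and $p_1$ lies in one of at most $2m$ residue classes modulo $t$.
Since also $p_1\le\exp(\log^2\ell)$, the sum of $1/p_1$ over all such primes is
$\ll t^{-1/m}+t^{-1}\log^2\ell$.  This proves \eqref{tcount}.

With $\Lambda$ the von Mangoldt function, we have
$\log g_\ell(M)=\sum_{t\mid g_\ell(M)}\Lambda(t)$.  The terms with
$t\le(\log\ell)^{4m}$ contribute at most
\[
s(\ell):=\sum_{t\le(\log\ell)^{4m},\ t\mid\ell^m-1}\Lambda(t).
\]
For larger $t$ the bound \eqref{tcount} is $O(z/\log^2\ell)$, while
$\sum_{t\mid\ell(\ell^m-1)}\Lambda(t)\ll\log\ell$.  Thus
\[
\sum_{M\le x/\ell}\log g_\ell(M)\ll\frac x\ell\,(s(\ell)+1),
\]
and the number of $M\le x/\ell$ with $g_\ell(M)>\ell^{1/6}$ is
$O\big(x(s(\ell)+1)/(\ell\log\ell)\big)$.

By the Brun--Titchmarsh inequality \cite{HR}, a reduced residue class modulo
$t\le\sqrt u$ contains $O(u/(\varphi(t)\log u))$ primes up to $2u$.  Therefore
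\[
\sum_{u<\ell\le2u}(s(\ell)+1)\ll\frac u{\log u}
\sum_{t\le(\log2u)^{4m}}\frac{\Lambda(t)}{\varphi(t)}
\ll\frac{u\log\log u}{\log u}.
\]
So the primes $\ell\in(u,2u]$ account for $O(x\log\log u/\log^2u)$ integers $N$.
Summing over $u=y,2y,4y,\dots$ gives the result.
\end{proof}

\section{The $N^{-\delta}$ results}
\label{sec:rate}

We now return to \eqref{basic}.  Call a vector $v\in\Z^{2d}$ \emph{isotropic} if
$\omega(v,vB^j)=0$ for all $j$, that is, if the vectors $vB^j$ span an isotropic
subspace.  The sequence $\omega(v,vB^j)$ satisfies a recurrence of order $D$.  So
if $v$ is not isotropic, there is some $j_0$ with $0<j_0<D$ for which
\[
\kappa=\omega(v,vB^{j_0})\ne0,\qquad\text{and then}\qquad|\kappa|\ll|v|^2.
\]
Let $\tau(q)$ denote the number of divisors of $q$.

\begin{lem}
\label{lem:key}
Suppose $A$ is ergodic and $v$ is not isotropic.  Let $q$ be a squarefree divisor
of $N$ such that each prime $\ell\mid q$ is independent of $N/\ell$.  Then for
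every unit vector $\psi\in\HH_N$,
\[
\E_j|c(vB^j)|^2\le\tau(q)\,(|\kappa|/q)^{\delta_0}.
\]
\end{lem}

\begin{proof}
Put $q_0=q/(q,\kappa)$, so that $(q_0,\kappa)=1$ and $q_0\ge q/|\kappa|$.  For $w$
modulo $N$, let $r(w)$ be the product of the primes $\ell\mid q_0$ modulo which
the sequence $\omega(vB^j,w)$ vanishes identically.  By
Lemma~\ref{lem:product},
\[
|\E_j\,e(\omega(vB^j,w)/N)|\le(r(w)/q_0)^{\delta_0}.
\]
For each $r\mid q_0$, Lemma~\ref{lem:uncertainty} with $v'=vB^{j_0}$ shows that
the set of $w$ with $r(w)=r$ has $\lambda$-measure at most $1/r$.  So by
\eqref{basic},
\[
\E_j|c(vB^j)|^2\le\sum_{r\mid q_0}\frac1r\Big(\frac r{q_0}\Big)^{\delta_0}
\le\tau(q_0)\,q_0^{-\delta_0}.\qedhere
\]
\end{proof}

We can now define the set $\NN$.  Put $y(N)=\exp(\sqrt{\log N})$, and let $q(N)$
be the product of the primes greater than $y(N)$ that divide $N$.  Let
\[
\NN=\{N\ge2:\ N\in\NN_{y(N)},\ q(N)\ge\sqrt N\}.
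\]
If $N\in\NN$ and $\ell\mid q(N)$, then $\exp(\log^2\ell)>N$, so that $\ell$ is
independent of $N/\ell$.  Thus Lemma~\ref{lem:key} applies with $q=q(N)$.

\begin{lem}
\label{lem:N}
The set $\NN$ contains all but $O(x\log\log x/\sqrt{\log x})$ of the integers up
to $x$, and all but $O(x^{2/3})$ of the primes up to $x$.
\end{lem}

\begin{proof}
The assertion about primes follows from \eqref{low}.  For the other it is enough
to consider $x/2<N\le x$.  By Lemma~\ref{lem:density} we may assume that
$N\in\NN_{y(x/2)}\subset\NN_{y(N)}$.  If $q(N)<\sqrt N$, then
\[
\sum_{t\mid N,\ t\le y(x)}\Lambda(t)\ge\log(N/q(N))>\tfrac12\log N.
\]
The sum of the left side over all $N\le x$ is $O(x\log y(x))$, so there are
$O(x/\sqrt{\log x})$ such $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:states}]
As $A$ is anisotropic, no nonzero vector $v$ is isotropic.  Each of the vectors
$vA^a$ with $0\le a<k$ has the same value of $\kappa$ as $v$.  Apply
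Lemma~\ref{lem:key} to these vectors with $q=q(N)$.  Since
$\tau(q)\ll q^{\delta_0/3}$, we get, with $\delta=\delta_0/6$,
\[
\E_j|c(vA^j)|^2\ll|v|^2N^{-2\delta}\qquad(v\ne0,\ N\in\NN).
\]
By \eqref{egorov},
\[
\langle\Op_N(f)U^j\psi,U^j\psi\rangle-\int f=\sum_{v\ne0}\hat f(v)\,c(vA^j),
\]
and the theorem follows from Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
Put $F=\Op_N(f)-(\int f)I$.  Let $\psi,\psi'$ be eigenfunctions of norm $1$, and
let $\phi_a=\psi+i^a\psi'$ for $0\le a\le3$.  By polarization, for every $j$,
\[
|\langle F\psi,\psi'\rangle|=|\langle FU^j\psi,U^j\psi'\rangle|
\le\frac14\sum_a|\langle FU^j\phi_a,U^j\phi_a\rangle|.
\]
Average over $j$.  Since $\|\phi_a\|\le2$, Theorem~\ref{thm:states} shows that
the right side becomes $O(\|f\|N^{-\delta})$.  The size of $\NN$ is given by
Lemma~\ref{lem:N}.
\end{proof}

\section{The scarring results}
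\label{sec:scars}

We first show that the hypothesis in part 1 of Theorem~\ref{thm:main} is
necessary.  When the isotropic subspace is invariant under $A$ itself, the
construction is Kelmer's \cite{kelmer}.

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
Let $W\ne0$ be isotropic with $WA^K=W$, and put $\Gamma=2(W\cap\Z^{2d})$.  By
\eqref{heis}, $T$ is a representation of $\Gamma/N\Gamma$.  If $n=Nn'\in\Gamma$
with $n'\in\Z^{2d}$, then either $N$ or $n'$ is even, so $T(n)=I$.  For all other
$n\in\Gamma$ the trace of $T(n)$ is $0$.  So the average of $T$ over
$\Gamma/N\Gamma$ has positive trace, and the space of vectors fixed by
$T(\Gamma)$ is nonzero.  This space is preserved by $U^K$, and therefore it
contains an eigenfunction $\psi$ of $U^K$ of norm $1$.  Write
$\psi=\sum_a\psi_a$ as a sum of at most $K$ nonzero orthogonal eigenfunctions of
$U$.

Fix a nonzero $w\in\Gamma$, and put
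\[
g(x)=\frac1{2K}\sum_{b=1}^{2K}e(bw\cdot x),\qquad f=|g|^2,\qquad Y=\Op_N(g).
\]
Then $\int f=1/(2K)$, $\Op_N(f)=Y^*Y$, and $Y\psi=\psi$.  By Cauchy's inequality,
\[
\sum_a\|\psi_a\|^2=1=\|Y\psi\|^2\le K\sum_a\|Y\psi_a\|^2.
\]
So $\langle\Op_N(f)\psi_a,\psi_a\rangle\ge\|\psi_a\|^2/K$ for some $a$, and
$\Delta(f,N)\ge1/(2K)$.
\end{proof}

We come to the classification.  Let $P^+(n)$ denote the largest prime factor of
$n$.  Fix a large $y$, and suppose that $N\in\NN_y$ and $n\mid2N$.  From the
definition of $\NN_y$,
\begin{equation}
\label{top}
\text{if }\ \ell=P^+(n)>y,\ \text{ then $\ell$ is independent of $n/\ell$.}
\end{equation}
Moreover, each prime power dividing $N$ is either a prime or at most $y$.  So
$P^+(n)\to\infty$ as $n\to\infty$, uniformly in $N$.

\begin{proof}[Proof of Theorem~\ref{thm:scars}, part 1]
By Lemma~\ref{lem:density} and \eqref{low}, the set $\NN_y$ has the required size
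when $y$ is large.  Let $\mu$ be a semiclassical measure along $\NN_y$, arising
from eigenfunctions $\psi_i\in\HH_{N_i}$.  Put
$c_i(n)=\langle T_{N_i}(n)\psi_i,\psi_i\rangle$, so that $c_i(nB)=c_i(n)$ and
\[
c_i(n)\to\hat\mu(n):=\int e(n\cdot x)\,d\mu(x).
\]
For $x\in\T^{2d}$, define the $B$-invariant subspace
\[
W(x)=\{n\in\Q^{2d}:\ nB^j\cdot x\in\Q\ \text{ for all }j\},
\]
which does not depend on the lift of $x$ to $\R^{2d}$.  The main point is that
for every $v\in\Z^{2d}$,
\begin{equation}
\label{star}
\hat\mu(v)=\int_{\{x:\ v\in W(x)\}}e(v\cdot x)\,d\mu(x).
\end{equation}

{\em First step:} Suppose that $v$ is not isotropic.  Then neither is $bv$, for
any integer $b\ge1$.  By \eqref{top} we may apply Lemma~\ref{lem:key} with
$q=P^+(N_i)$, and we find that $\hat\mu(bv)=0$.  So $v\cdot x$ is uniformly
distributed modulo $1$ with respect to $\mu$, and
\begin{equation}
\label{null}
\mu\{x:v\in W(x)\}=0.
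\end{equation}
Thus both sides of \eqref{star} vanish.

{\em Second step:} Suppose that $v$ is isotropic.  Let $\Gamma$ be the lattice
generated by the vectors $vB^j$, and let $\hat\Gamma$ be its character group.  By
\eqref{heis}, $T_{N_i}$ is a representation of $\Gamma/2N_i\Gamma$.  Hence
\[
c_i(n)=\sum_\chi\sigma_i(\chi)\chi(n)\qquad(n\in\Gamma),
\]
where $\sigma_i$ is a probability measure on the characters of order dividing
$2N_i$.  The measure $\sigma_i$ is $B$-invariant, because $c_i$ is.  Let $\sigma$
be the image of $\mu$ under the map that sends $x$ to the character
$n\mapsto e(n\cdot x)$ of $\Gamma$.  Then $\sigma_i\to\sigma$ weakly.  Passing to
a subsequence, we may assume that $\sigma_i(\chi)\to a(\chi)$ for each of the
countably many characters $\chi$ of finite order.  Note that
$a(\chi)\le\sigma(\{\chi\})$.

Fix $b\ge1$.  Let $\chi$ have order $n\mid2N_i$, where $\ell=P^+(n)>\max(y,b)$.
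Then $\chi(bvB^j)=e(u_j/n)$ for a recurrence $(u_j)$ modulo $n$.  This recurrence
does not vanish identically modulo $\ell$, since the $vB^j$ generate $\Gamma$ and
$\ell\nmid b$.  By \eqref{top} and Lemma~\ref{lem:product},
\[
|\E_j\,\chi(bvB^j)|\le\ell^{-\delta_0}.
\]
As $\sigma_i$ is $B$-invariant, the contribution to $c_i(bv)$ from the characters
of order greater than $Q$ therefore tends to $0$ as $Q\to\infty$, uniformly in
$i$.  Letting $i\to\infty$ and then $Q\to\infty$, we get
\begin{equation}
\label{atoms}
\hat\mu(bv)=\sum_\chi a(\chi)\chi(v)^b\qquad(b\ge1).
\end{equation}
Let $\sigma'$ be the nonnegative measure obtained from $\sigma$ by removing the
mass $a(\chi)$ at each $\chi$ of finite order.  By \eqref{atoms}, the image of
$\sigma'$ under $\chi\mapsto\chi(v)$ is a multiple of Haar measure on the circle.
So $\sigma'$ has no atoms, and $a(\chi)=\sigma(\{\chi\})$.  Now $x$ gives a
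character of finite order if and only if $v\in W(x)$.  Thus \eqref{atoms} with
$b=1$ is \eqref{star}.

{\em Third step:} Let $m_x$ be the Haar probability measure on the coset
$x+\T_{W(x)}$.  Then $\hat m_x(v)$ is $e(v\cdot x)$ if $v\in W(x)$, and is $0$
otherwise.  So \eqref{star} says that
\[
\mu=\int m_x\,d\mu(x).
\]
The numbers $n\cdot x$ with $n\in W(x)$ are rational, so the coset
$x+\T_{W(x)}$ contains a rational point.  In particular, only countably many
measures $m_x$ occur.

It remains to see that $W(x)$ is isotropic for $\mu$-almost all $x$.  By
\eqref{null}, for almost all $x$ we have $\omega(v,vB)=0$ for every $v\in W(x)$.
Polarizing this relation, and using $\omega(w,vB)=-\omega(v,wB^{-1})$, we get
\[
\omega(v,w(B-B^{-1}))=0\qquad(v,w\in W(x)).
\]
Since $\pm1$ are not eigenvalues of $B$, the matrix $B-B^{-1}$ maps $W(x)$ onto
itself.  Hence $\omega$ vanishes on $W(x)$, and $m_x$ is a linear scar.
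\end{proof}

Finally we explain why a set of small positive density has to be removed.  The
reason is that a set of density $1$ contains large multiples of every integer.

\begin{proof}[Proof of Theorem~\ref{thm:scars}, part 2]
Let $C=\left(\begin{smallmatrix}1&2\\2&5\end{smallmatrix}\right)$, and let $A$ be
the block diagonal matrix with blocks $C^{-1}$ and $C$.  One checks from
\eqref{egorov} that we may take $(U\psi)(y)=\psi(C^{-1}y)$.  Let $\mathcal O$ be
a periodic orbit of $C$ on $\T^2$, consisting of points with denominator $r$, and
let $\nu_{\mathcal O}$ be the uniform measure on $\mathcal O$.  If $r\mid N$, the
normalized indicator function $\psi$ of $N\mathcal O\subset(\Z/N\Z)^2$ is an
eigenfunction.  For fixed $n$ and large $N$, we have $c(n)=0$ if $n_1\ne0$, and
$c(n)=\hat\nu_{\mathcal O}(n_2)$ if $n_1=0$.  So along any set of density $1$,
the product of Lebesgue measure with $\nu_{\mathcal O}$ is a semiclassical
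measure.

The semiclassical measures along a given set form a weakly closed set.  By a
theorem of Sigmund \cite{sigmund}, the measures $\nu_{\mathcal O}$ are weakly
dense among the $C$-invariant probability measures.  Hence the product of
Lebesgue measure with any $C$-invariant probability measure $\nu$ is
semiclassical.  Choose $\nu$ to be singular and without atoms, for instance a
suitable Markov measure.  No power of $C$ preserves a one-dimensional subtorus of
$\T^2$, so the projection of a linear scar to the second factor is a point mass
or Lebesgue measure.  Thus our product measure is not a countable convex
combination of linear scars.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS}
S.~Bhakta and I.~E. Shparlinski.
\newblock On the equidistribution of eigenfunctions of higher dimensional cat
maps modulo prime powers.
\newblock arXiv:2611.13720, 2026.

\bibitem{bourgain-mordell}
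J.~Bourgain.
\newblock Mordell's exponential sum estimate revisited.
\newblock {\em J. Amer. Math. Soc.}, 18(2):477--499, 2005.

\bibitem{bourgain-cat}
J.~Bourgain.
\newblock A remark on quantum ergodicity for CAT maps.
\newblock In {\em Geometric aspects of functional analysis}, volume 1910 of
{\em Lecture Notes in Math.}, pages 89--98. Springer, 2007.

\bibitem{bourgain-rings}
J.~Bourgain.
\newblock Exponential sum estimates in finite commutative rings and applications.
\newblock {\em J. Anal. Math.}, 101:325--355, 2007.

\bibitem{BGK}
J.~Bourgain, A.~A. Glibichuk, and S.~V. Konyagin.
\newblock Estimates for the number of sums and products and for exponential sums
in fields of prime order.
\newblock {\em J. London Math. Soc.}, 73:380--398, 2006.

\bibitem{BdB}
A.~Bouzouina and S.~De Bi\`evre.
\newblock Equipartition of the eigenfunctions of quantized ergodic maps on the
torus.
\newblock {\em Comm. Math. Phys.}, 178:83--105, 1996.

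\bibitem{DJ}
S.~Dyatlov and M.~J\'ez\'equel.
\newblock Semiclassical measures for higher-dimensional quantum cat maps.
\newblock {\em Ann. Henri Poincar\'e}, 25:1545--1605, 2024.

\bibitem{FND}
F.~Faure, S.~Nonnenmacher, and S.~De Bi\`evre.
\newblock Scarred eigenstates for quantum cat maps of minimal periods.
\newblock {\em Comm. Math. Phys.}, 239:449--492, 2003.

\bibitem{GK}
A.~A. Glibichuk and S.~V. Konyagin.
\newblock Additive properties of product sets in fields of prime order.
\newblock In {\em Additive combinatorics}, volume 43 of {\em CRM Proc. Lecture
Notes}, pages 279--286. Amer. Math. Soc., 2007.

\bibitem{GNW}
D.~Gross, S.~Nezami, and M.~Walter.
\newblock Schur--Weyl duality for the Clifford group with applications.
\newblock {\em Comm. Math. Phys.}, 385:1325--1393, 2021.

\bibitem{HR}
H.~Halberstam and H.-E. Richert.
\newblock {\em Sieve methods}.
\newblock Academic Press, 1974.

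\bibitem{HB}
J.~H. Hannay and M.~V. Berry.
\newblock Quantization of linear maps on a torus: Fresnel diffraction by a
periodic grating.
\newblock {\em Physica D}, 1:267--290, 1980.

\bibitem{kelmer}
D.~Kelmer.
\newblock Arithmetic quantum unique ergodicity for symplectic linear maps of the
multidimensional torus.
\newblock {\em Ann. of Math.}, 171:815--879, 2010.

\bibitem{kim}
E.~Kim, with an appendix by T.~C. Anderson and R.~J. Lemke Oliver.
\newblock Characterizing the support of semiclassical measures for
higher-dimensional cat maps.
\newblock arXiv:2410.13449, 2024.

\bibitem{KORS}
P.~Kurlberg, A.~Ostafe, Z.~Rudnick, and I.~E. Shparlinski.
\newblock On quantum ergodicity for higher dimensional cat maps.
\newblock {\em Comm. Math. Phys.}, 406, 2025.  arXiv:2411.05997.

\bibitem{KP}
P.~Kurlberg and C.~Pomerance.
\newblock On the periods of the linear congruential and power generators.
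\newblock {\em Acta Arith.}, 119:149--169, 2005.

\bibitem{KR}
P.~Kurlberg and Z.~Rudnick.
\newblock On quantum ergodicity for linear maps of the torus.
\newblock {\em Comm. Math. Phys.}, 222(1):201--227, 2001.

\bibitem{OSV}
A.~Ostafe, I.~E. Shparlinski, and J.~F. Voloch.
\newblock Equations and character sums with matrix powers, Kloosterman sums over
small subgroups and quantum ergodicity.
\newblock {\em Int. Math. Res. Not.}, 2023.  arXiv:2110.10941.

\bibitem{peluse}
S.~Peluse.
\newblock On exponential sums over orbits in $\F_p^d$.
\newblock arXiv:1606.03495, 2016.

\bibitem{riviere}
G.~Rivi\`ere.
\newblock Entropy of semiclassical measures for symplectic linear maps of the
multidimensional torus.
\newblock {\em Int. Math. Res. Not.}, 2011(11):2396--2443, 2011.

\bibitem{sigmund}
K.~Sigmund.
\newblock Generic properties of invariant measures for Axiom A diffeomorphisms.
\newblock {\em Invent. Math.}, 11:99--109, 1970.

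\bibitem{tao}
T.~Tao.
\newblock The sum-product phenomenon in arbitrary rings.
\newblock {\em Contrib. Discrete Math.}, 4(2):59--82, 2009.

\bibitem{TV}
T.~Tao and V.~Vu.
\newblock {\em Additive combinatorics}.
\newblock Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
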